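# Non-power words are almost surjective on finite simple groups of large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shalev conjectured that a word $w$ which is not a proper power is surjective on all finite simple groups $G$ of large rank. We prove that $w$ misses at most $|G|^{1-c}$ elements, where $c=c(w)>0$. In alternating groups it can miss only elements of bounded order. We also prove that each Engel word is surjective on all sufficiently large finite simple groups, except possibly for linear and unitary groups whose rank and field are both large, and on all adjoint simple algebraic groups.

## 1. Introduction

For a word $w$ in a free group $F$ and a group $G$, let $w(G)$ be the set of values of $w$ in $G$. The Engel words are $e_0=x$ and $e_n=[e_{n-1},y]$, where $[x,y]=x^{-1}x^y$ and $x^y=y^{-1}xy$. Lucchini and Spiga [LSp] studied the solutions of $e_n(x,y)=1$ in finite simple groups. We study word equations with an arbitrary right-hand side. Shalev made two conjectures about them (see [Sh] and [BGG, §1]).

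**Conjecture 1.** If $w\neq1$ is not a proper power, then $w(G)=G$ for all alternating groups of large degree and all finite simple groups of Lie type of large rank.

**Conjecture 2.** Every Engel word is surjective on every non-abelian finite simple group.

### Previous results

Let $w\ne1$ and let $G$ be a large finite simple group. Larsen [La] proved that $|w(G)|\ge |G|^{1-o(1)}$. Larsen and Shalev [LS] proved that $|w(A_m)|\ge m^{-4-o(1)}|A_m|$, and that $|w(G)|\ge c|G|/r$ in rank $r$ outside the linear and unitary types. Larsen, Shalev and Tiep [LST] proved that $w(G)^2=G$. Schneider and Thom [ST] proved that word images become dense in the normalized Hamming and rank metrics. In unbounded rank, none of these results shows that $w(G)$ contains even a positive proportion of $G$. Conjecture 1 is false without the hypothesis on the rank [JLO].

The case $n=1$ of Conjecture 2 is the Ore conjecture, proved in [LOST]. For general $n$, Bandman, Garion and Grunewald [BGG] treated $\mathrm{PSL}_2(q)$ with $q\ge q_0(n)$. Even over algebraically closed fields, surjectivity was known only for some groups of rank at most two; see [Go] and [GKP, Remark 3.11].

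### New results

In Theorems A and B, $w\neq1$ is any word that is not a proper power.

**Theorem A.** There are $c>0$ and $r_0$, depending only on $w$, with the following property. If $G$ is alternating of degree at least $r_0$, or finite simple of Lie type of rank at least $r_0$, then
$$|G\setminus w(G)|\le |G|^{1-c}.$$
In particular, $w(G)$ contains every $g$ with $|C_G(g)|<|G|^c$.

**Theorem B.** There is $C(w)$ such that every element of $A_m$ of order greater than $C(w)$ lies in $w(A_m)$. For each $q$ there is $C(w,q)$ with the same property for all simple classical groups over $\mathbb F_q$.

**Theorem C.** Fix $n\ge1$.

1. For every $B$, the word $e_n$ is surjective on all but finitely many of the non-abelian finite simple groups that are not of the form $\mathrm{PSL}_m(q)$ or $\mathrm{PSU}_m(q)$ with both $m>B$ and $q>B$.
2. In a simple algebraic group over an algebraically closed field, every non-central element is a value of $e_n$. In particular, $e_n$ is surjective on adjoint groups.

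Theorems A and C show that $|e_n(G)|/|G|\to1$ as $|G|\to\infty$ over all non-abelian finite simple groups. We do not prove either conjecture in full.

For Theorem A we construct a permutation value $g_0$ of $w$ that can be altered almost arbitrarily on a marked set meeting all its cycles. A Rokhlin lemma then shows that almost every element is conjugate to such an alteration.

Building actions from paths labelled by $w$ is in the spirit of work on infinite permutations [DM]. The use of several scales in §4 follows the idea of Ornstein–Weiss quasi-tilings. Sections 6 and 7 build on the Ellers–Gordeev approach to commutators [EG].

## 2. Notation and quoted results

Groups act on the right. A *space* $V$ is one of the following:

- a finite set, in which case $\dim V$ means $|V|$;
- a vector space over $\mathbb F=\mathbb F_q$ (the *linear case*);
- a non-degenerate symplectic space over $\mathbb F=\mathbb F_q$, or a non-degenerate unitary space over $\mathbb F=\mathbb F_{q^2}$;
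- a quadratic space over $\mathbb F=\mathbb F_q$ with non-degenerate polar form.

The symbol $\perp$ denotes disjoint union, direct sum or orthogonal sum, as appropriate. We write $b^{\perp N}$ for the sum of $N$ copies of $b$.

Let $I(V)$ be the automorphism group of $V$, and let $\Omega(V)$ be its subgroup $\mathrm{Alt}$, $\mathrm{SL}$, $\mathrm{Sp}$, $\mathrm{SU}$ or $\Omega$. This is the kernel of a homomorphism $\Theta:I(V)\to A$ satisfying $\Theta(g\perp h)=\Theta(g)\Theta(h)$. It is given by the sign, determinant, spinor norm or Dickson invariant. The group $A$ is abelian of order at most $\max(4,q+1)$. In particular, even permutations of isomorphic summands lie in $\Omega(V)$.

Every space is a sum of minimal non-zero spaces, called *atoms*. There are at most two types of atom, $W_1$ and $W_2$, and $W_1\perp W_1\cong W_2\perp W_2$. If there is only one type we put $W_1=W_2$.

For $g\in I(V)$, let $\mu(g)$ be the largest dimension of an eigenspace of $g$ over $\overline{\mathbb F}$. For a permutation, let $\mu(g)$ be the number of cycles, including fixed points.

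Besides the theorems of Witt, Warning and Zsigmondy, we use the following results.

- **(O)** If $\dim V$ exceeds an absolute constant, every element of $\Omega(V)$ is a commutator in $\Omega(V)$ [LOST].
- **(W)** If $g\in I(V)$ is indecomposable with respect to $\perp$, then $\mu(g)\le2$ [Wa].
- **(EG)** In a Chevalley group over a field, or a finite twisted Chevalley group, every non-central element is conjugate into $UU^-$. Here $U$ and $U^-$ are the unipotent radicals of opposite Borel subgroups [EG, CEG].
- **(H)** A non-principal ultraproduct of the difference fields $(\overline{\mathbb F}_p,\ c\mapsto c^{p^a})$, with $p^a\to\infty$, is existentially closed among difference fields [Hr].

Call $g\in I(V)$ a *value* if $g\in w(\Omega(V))$. Values are closed under $\perp$ and under conjugation by $I(V)$. Our main technical result is the following.

**Theorem 1.** If $w\ne 1$ is not a proper power, there is $\varepsilon=\varepsilon(w)>0$ such that, for every space $V$, every $g\in\Omega(V)$ with $\mu(g)\le\varepsilon\dim V$ is a value.

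## 3. Permutation values that can be altered

We may assume that $w=a_1\cdots a_L$ is cyclically reduced, that $L\ge2$, that every generator of $F$ occurs in $w$, and that $a_L=x$ is a generator. Since $w$ is neither a proper power nor conjugate to $w^{-1}$:

$(*)$ The $L$ cyclic rotations of $w$ and the $L$ cyclic rotations of $w^{-1}$ are pairwise distinct.

A *graph* has directed edges labelled by generators, with at most one incoming and one outgoing edge of each label at each vertex. If there is always exactly one of each, the graph is an $F$-set. Any finite graph can be completed to an $F$-set by adding edges.

A *state* is a pair $(v,i)$, where $v$ is a vertex and $i\in\mathbb Z/L$. A *step of index $i$* goes from $(v,i-1)$ to $(va_i,i)$. A *trajectory* is a maximal sequence of consecutive steps; it never backtracks. In a finite $F$-set, the trajectories are closed and correspond to the cycles of $w$. By $(*)$, a path of length $L$ is traversed by at most one sequence of $L$ consecutive steps, counting both directions.

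If an edge $f$ has label $y$ and $a_i=y^{\pm1}$, exactly one step of index $i$ crosses $f$. We call it the *passage* $f[i]$.

A *family of sockets* is a set of 5-tuples $(f_0,\dots,f_4)$ of $x$-edges, with all these edges distinct, such that each tuple has the following *chains*:

- $f_0[i]\to f_1[i]\to f_2[i]\to f_3[i]\to f_4[i]$, for each $i<L$ with $a_i=x$;
- $f_4[i]\to f_3[i]\to f_2[i]\to f_1[i]\to f_0[i]$, for each $i$ with $a_i=x^{-1}$;
- $f_1[L]\to f_3[L]$ and $f_2[L]\to f_4[L]$.

Here $\sigma\to\tau$ means that $\tau$ comes exactly $10L$ steps after $\sigma$, and that no step in between crosses an edge of any socket in the family. We call $f_0[L]$ the *free passage* of the socket, and the terminal vertex of $f_0$ its *mark*.

**Lemma 2.** Let $X$ be a finite $F$-set with a family of sockets, and let $P$ be the set of marks. Attach a space $W_v$ to each $v\in X$, using the same space throughout each orbit and each socket. Let $F$ act on $V=\perp_{v\in X}W_v$ by permuting the summands, and suppose it acts by elements of $\Omega(V)$. Let $g_0$ be the action of $w$, and put $V_P=\perp_{p\in P}W_p$. Then $g_0h$ is a value for every commutator $h$ of elements of $\Omega(V_P)$.

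*Proof.* Write $h=bab^{-1}a^{-1}$ and put $(c_0,\dots,c_4)=(h,a,b,a^{-1},b^{-1})$. Then
$$c_0c_1c_2c_3c_4=c_1c_3=c_2c_4=1.\tag{1}$$
For each $j$, the summands at the terminal vertices of the edges $f_j$ form a copy of $V_P$. Let $c\in\Omega(V)$ act as $c_j$ on the $j$-th copy and trivially elsewhere. Replace $x$ by $xc$, keeping the other generators.

Take one copy of $V$ for each $i\in\mathbb Z/L$, so that there is one summand for each state. Let the new $a_i$ map layer $i-1$ to layer $i$. The new value of $w$ is the return map on layer $0$. These maps just move summands along steps, except that the $|P|$ passages $f_j[i]$ together carry $c_j$ if $a_i=x$, and $c_j^{-1}$ if $a_i=x^{-1}$.

Consider an arrow $\sigma\to\tau$ and an integer $0\le t<10L$. The $|P|$ states reached $t$ steps after the passages $\sigma$ lie in one layer and carry a copy of $V_P$. These sets of states are pairwise disjoint, since $\sigma$ and $t$ are recovered by going back to the most recent socket edge. On each such copy, change coordinates by the product of the $c_j^{\pm1}$ met so far in its chain.

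By (1), the product along each whole chain is $1$. So all the factors $c_j^{\pm1}$ disappear, except for $c_0=h$ on the free passages. The new value of $w$ is therefore conjugate to $g_0h$. ∎

**Proposition 3.** There is an integer $K=K(w)$ such that, for every $m\ge K$, some $F$-set of size $m$ has a family of sockets and satisfies:

1. all generators act as even permutations;
2. every cycle of $w$ has length at most $K$ and contains a mark;
3. at least $m/K$ marks are fixed by $w$.

*Proof.* It suffices to construct, for all $m\ge m_0$, an $F$-set satisfying condition 1 in which every cycle contains a mark and some mark is fixed. We can then take $K=2m_0$ and use disjoint unions of such sets with sizes in $[m_0,2m_0)$.

*Step 1: stars.* An *open star* is the neighbourhood of radius $L$ of an edge $f$ in the Cayley graph of $F$. The Schreier graph of $\langle w\rangle$ is a cycle $C$ of length $L$, labelled $w$, with trees attached. The *closed star* is the neighbourhood of radius $L$ of $C$; here we let $f$ be the edge of $C$ belonging to $a_L$. In both cases we call $f$ the *centre*.

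In the closed star, $f[L]$ lies on a closed trajectory of length $L$, which we also call $C$. By $(*)$, any other trajectory runs along fewer than $L$ consecutive edges of that cycle.

Apart from this one passage, then, each passage of a centre lies on a trajectory that crosses the centre exactly once. This trajectory begins with a descent of length $L$ from a leaf and ends with an ascent of length $L$ to a leaf. By $(*)$, all these entry and exit leaves are distinct.

We *link* a passage $\sigma$ to a passage $\tau$ in another star by joining the exit leaf of $\sigma$ to the entry leaf of $\tau$ with a new path. Its length is at least $L$, and it is labelled by a subword of $www\cdots$ that continues the trajectory of $\sigma$ into that of $\tau$. If $\sigma$ and $\tau$ have the same index, we can make $\tau$ come exactly $10L$ steps after $\sigma$.

Linking five stars in this way produces a socket. We use open stars for $f_1,\dots,f_4$. The socket is called *open* or *closed* according to the star used for $f_0$.

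*Step 2: a gadget.* Let $\Gamma_0$ consist of one closed socket and, for each generator $y$, one *junction*. A junction is an open star whose centre, the *junction edge*, has label $y$. For each passage $\sigma$ of this edge we add two open sockets. We link the free passage of the first to $\sigma$, and we link $\sigma$ to the free passage of the second.

The only closed trajectory in $\Gamma_0$ is $C$. Indeed, by $(*)$, a trajectory that traverses a linking path is the one for which that path was built. It follows finitely many links and stops at an unused leaf. A closed trajectory that avoids the linking paths lies in a single star, so it is $C$.

Attach trees to $\Gamma_0$ until every vertex at distance less than $L$ from $\Gamma_0$ has full valency. Call the result $\Gamma$. Complete it to a finite $F$-set $X_0$ by adding *new* edges between its leaves.

Every trajectory of $X_0$ other than $C$ uses new edges. The cyclic word formed by the new edges it crosses is reduced. Otherwise the trajectory would enter $\Gamma$ at a leaf and next leave it at the same leaf. It would then traverse the path of length $L$ from that leaf to $\Gamma_0$ in both directions, contrary to $(*)$.

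*Step 3: many gadgets and few cycles.* Free groups are residually finite. So we can label the new edges by elements of a finite group $Q$ in such a way that each of these finitely many cyclic words has order at least $4|X_0|$.

Form the corresponding cover $X_0\times Q$, in which the edges of $\Gamma$ preserve the second coordinate. It contains $|Q|$ disjoint copies of $\Gamma$. Apart from the copies of $C$, it has at most $|Q|/4$ trajectories.

For large $m$, form an $F$-set of size $m$ from copies of this cover and fewer than $|X_0||Q|$ fixed points. Suppose it contains $N$ copies of $\Gamma$. Then it has at most $N/2$ trajectories other than the copies of $C$. On each of them choose an edge outside all copies of $\Gamma$, and let $E$ be the set of chosen edges.

*Step 4: surgery.* Pair the edges of $E$ with distinct junction edges having the same labels, and exchange the terminal vertices within each pair. If a generator now acts as an odd permutation, also exchange the terminal vertices of two unused junction edges with that label. The result is an $F$-set satisfying condition 1. The sockets and the copies of $C$ are unchanged, so some mark is fixed by $w$.

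A trajectory that uses no altered edge is an old trajectory avoiding $E$, hence a copy of $C$. A step across an altered edge shares its initial or final state with an old passage $\sigma$ of a junction edge. Its trajectory therefore contains the free passage linked before or after $\sigma$. Thus every trajectory contains a free passage, and every cycle of $w$ contains a mark. ∎

## 4. A Rokhlin lemma

A *tower of height $k$* for $g\in I(V)$ is a decomposition $V=B_0\perp\dots\perp B_{k-1}\perp R$ such that, for each $i<k-1$:

- $g$ maps $B_i$ onto $B_{i+1}$;
- $g$ maps the sum of the summands other than $B_i$ onto the sum of those other than $B_{i+1}$.

The second condition is automatic except in the linear case.

**Lemma 4.** For all $k$ and $\eta>0$ there is $\varepsilon>0$ such that every $g\in I(V)$ with $\mu(g)\le\varepsilon\dim V$ has a tower of height $k$ with $\dim R\le\eta\dim V$.

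*Proof.* For sets, cut each cycle into segments of length $k$.

In the linear case, replace $V$ by the symplectic space $V\oplus V^*$, and use only subspaces compatible with this direct sum. A tower made of such subspaces restricts to a tower in $V$.

We may therefore assume that there is a form $\beta$, on a space of dimension $D>0$. Note that $\varepsilon D\ge1$. A *column of height $l$* is a subspace $H\perp Hg\perp\dots\perp Hg^{l-1}$, where $H$ is a hyperbolic plane.

*Claim.* Let $S$ be an orthogonal sum of $t$ columns, and put $R=S^\perp$. Suppose that
$$\dim R\ge\eta D,\qquad tl\le\eta D/100,\qquad l\varepsilon\le\eta/200.$$
Then $R$ contains a column of height $l$.

Put $Y=(\sum_{|j|\le2l}Sg^j)^\perp$. Its codimension $\kappa$ in $R$ is at most $8lt$, and $Yg^j\subseteq R$ for $|j|\le 2l$.

Consider the vectors $u\in Y$ satisfying $\beta(ug^i,u)=0$ for $0\le i<2l$. In a quadratic space, replace the equation for $i=0$ by the condition that $u$ is singular. These are quadratic equations over $\mathbb F_q$, so Warning's second theorem gives at least $|\mathbb F|^{\dim Y-4l}$ solutions. In the linear case we use only $u\in Y\cap V$, and all such vectors are solutions. In every case we have at least
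$$|\mathbb F|^{\eta D/2-\kappa-4l}$$
vectors $u$.

Call $u$ *bad* if $uf(g)\in Y^\perp$ for some non-zero $f=\sum_{|i|<2l}f_iT^i$. We have $uf(g)\in R$, $\dim(R\cap Y^\perp)=\kappa$ and $\dim\ker f(g)\le4l\varepsilon D$. So there are at most
$$|\mathbb F|^{4l+\kappa+4l\varepsilon D}$$
bad vectors. Since $2\kappa+8l+4l\varepsilon D\le0.22\,\eta D$, some solution $u$ is not bad.

For this $u$ there is $v\in Y$ with $\beta(ug^i,v)=\delta_{i0}$ for $|i|<2l$. Put $v'=v+\sum_{0\le j<l}\alpha_jug^j$. Then
$$\beta(ug^i,v')=\delta_{i0}\quad(|i|<l),\qquad \beta(v'g^i,v')=\beta(vg^i,v)\pm\overline{\alpha_i}\quad(0<i<l).$$
Choose $\alpha_1,\dots,\alpha_{l-1}$ to make the last expressions vanish. Choose $\alpha_0$ to make $v'$ isotropic, or singular in a quadratic space. In the linear case simply take $v'=v\in V^*$. Then $H=\langle u,v'\rangle$ generates a column of height $l$ in $R$. This proves the claim.

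Now put $s=\lceil200/\eta\rceil+2$, $l_j=2^{s-j}k$ for $1\le j\le s$, and $\varepsilon=\eta/(200l_1)$. Let $t_j=\eta D/(100l_j)$, so that $t_j\ge2$ and $t_j=2t_{j-1}$. At stage $j$, keep adding columns of height $l_j$ as long as $\dim R\ge\eta D$ and the total number of columns is at most $t_j$.

Suppose $\dim R$ never drops below $\eta D$. Then each stage $j\ge2$ adds $\lfloor t_j\rfloor-\lfloor t_{j-1}\rfloor\ge t_j/4$ columns, of total dimension at least $\eta D/200$. This is impossible by the choice of $s$. So $\dim R$ does drop below $\eta D$. Cutting all columns into columns of height $k$ gives the tower. ∎

## 5. Proofs of Theorems 1, A and B

*Proof of Theorem 1.* Take $K$ from Proposition 3, and apply Lemma 4 with $k=4K^2$ and $\eta=1/(4K)$. Let $V\neq0$ be a sum of $m$ atoms. Since $\dim V\ge1/\varepsilon$, decreasing $\varepsilon$ lets us assume that $m$ is large in terms of $w$.

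Write $V\cong W_1^{\perp m_1}\perp W_2^{\perp m_2}$ with $m_1,m_2\ge K$. Let $X=X_1\sqcup X_2$, where $X_i$ is the $F$-set of size $m_i$ from Proposition 3. Attach $W_i$ to the points of $X_i$. This gives a space $V'\cong V$ and an element $g_0\in\Omega(V')$ as in Lemma 2.

Cut the cycles of $w$ on $X$ into *strands* $p,pw,\dots,pw^{l-1}$, where $p$ and $pw^l$ are consecutive marks. Every strand has length at most $K$. The strands of length at least two have total length at most $(1-1/K)m$. Pack them greedily into bins of capacity $k$, keeping $X_1$ and $X_2$ separate. The number of bins is at most
$$\frac{(1-1/K)m}{k-K}+2\le\Bigl(1-\frac3{4K}\Bigr)\frac mk+2<(1-\eta)\frac mk .$$

The base $B_0$ of the tower for $g$ therefore has more atoms than there are bins. So we can split off from $B_0$ one atom $W$ of the required type for each bin. Lay the strands of that bin consecutively along $W,Wg,\dots,Wg^{k-1}$, identifying successive summands by $g$. By Witt cancellation, this extends to an identification of $V'$ with $V$.

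Every unmarked vertex $v$ has a predecessor in its strand. Hence $h=g_0^{-1}g$ fixes $W_v$ pointwise and preserves the sum of the other summands. It follows that $h\in I(V_P)\cap\Omega(V)=\Omega(V_P)$. Since $\dim V_P\ge m/K$ is large, $h$ is a commutator by (O). By Lemma 2, $g=g_0h$ is a value. ∎

*Proof of Theorem A.* Each group in question is a central quotient of some $\Omega(V)$. Put $D=\dim V$. By Theorem 1, it suffices to bound the proportion of elements with $\mu(g)>\varepsilon D$.

For permutations,
$$\sum_{g\in S_D}D^{\mu(g)}=D(D+1)\cdots(2D-1)\le4^DD!.$$
So the proportion in $A_D$ is at most $2\cdot4^DD^{-\varepsilon D}$, which suffices.

In the other cases, such an element $g$ has an eigenspace of dimension greater than $\varepsilon D$. The minimal polynomial $f$ of the corresponding eigenvalue has degree $d<1/\varepsilon$. Fix $f$, and put $t=\lfloor\varepsilon D/(4d)\rfloor$. Count the pairs consisting of an element $g\in I(V)$ and a linearly independent tuple
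$$(v_ig^j)_{1\le i\le t,\ 0\le j<d}\qquad\text{with }v_if(g)=0 .$$

Each element under consideration occurs in at least $|\mathbb F|^{dt(\varepsilon D-1)}$ pairs. On the other hand, a tuple determines its own image under $g$. So each $I(V)$-orbit of tuples contributes at most $|I(V)|$ pairs. By Witt's theorem there are at most $|\mathbb F|^{(dt)^2}$ orbits.

For large $D$, these elements therefore form a proportion at most $|\mathbb F|^{-\varepsilon^2D^2/8}$ of $I(V)$. There are at most $|\mathbb F|^{1+1/\varepsilon}$ choices for $f$. Since $|I(V):\Omega(V)|\le q+3$ and $|G|\le|\mathbb F|^{D^2}$, the required bound follows.

The last assertion of the theorem holds because $G\setminus w(G)$ is a union of conjugacy classes. ∎

**Lemma 5.** For every $b\in I(W)$, some $b^{\perp N}$ with $N\ge 1$ is a value. We can take $N$ to depend only on $w$, the order of $b$ and $|A|$.

*Proof.* Let $b$ have order $o$. In a suitable free nilpotent quotient of $F$, the image of $w$ is central of infinite order. Factor out $w^o$, and use the residual finiteness of finitely generated nilpotent groups. This gives a finite quotient $Q$ of $F$ in which $w$ is central of order $o$.

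Induce the action $w\mapsto b$ from $\langle w\rangle$ to $Q$. Then $w$ acts as $b$ on every copy of $W$. On the sum of $|A|$ copies of the induced space, all generators act by elements of $\Omega$. ∎

Decompose $g\in\Omega(V)$ into indecomposable summands. Call a summand *small* if its dimension is less than $4/\varepsilon$, and let $V_{\rm big}$ be the sum of the others. By (W), the restriction of $g$ to $V_{\rm big}$ has $\mu\le\frac\varepsilon2\dim V_{\rm big}$. So Theorem 1 gives the following, for any $C_1\ge1$.

$(\dagger)$ Suppose that, after discarding collections of small summands that are values, the remaining small summands have total dimension at most $C_1$. If $\dim V_{\rm big}\ge2C_1/\varepsilon$, then $g$ is a value.

*Proof of Theorem B.* For sets, or for fixed $q$, there are finitely many isomorphism types of small summand. By Lemma 5, we can apply $(\dagger)$ with $C_1$ depending only on $w$ and $q$. Hence all indecomposable summands of a non-value in $\Omega(V)$ have bounded dimension. In particular, its order is bounded. ∎

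## 6. Engel words in bounded rank

From now on $w=e_n$. The normal closure of $x$ is free on the conjugates $x^{y^i}$. The word $e_n$ belongs to a basis of this subgroup, since it contains $x^{y^n}$ exactly once. Any root of $e_n$ lies in the same subgroup, so $e_n$ is not a proper power.

**Proposition 6.** Let $\mathbf G$ be a simply connected simple Chevalley group scheme. Every non-central element is a value of $e_n$ in each of the following groups:

- $\mathbf G(k)$, for any algebraically closed field $k$;
- any sufficiently large finite group $\mathbf G(\overline{\mathbb F}_p)^\sigma$, where $\sigma$ is a Steinberg endomorphism.

*Proof.* Let $k$ be algebraically closed, and let $\mathcal K=k((t^{\mathbb R}))$ be the field of Hahn series. Its valuation ring $\mathcal O$ is henselian. Let $T$ be the standard maximal torus of $\mathbf G$.

Choose $y=\lambda(t)\in T(\mathcal K)$, where $\lambda$ is a real cocharacter in a suitable open Weyl chamber. We choose the chamber so that the maps $u\mapsto u^y$ on $U$ and $v\mapsto v^{y^{-1}}$ on $U^-$ multiply all root coordinates by positive powers of $t$. These maps are defined over $\mathcal O$, and they reduce to the constant map $1$ over $k$.

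Put $\delta(z)=[z,y]$, so that $e_n(z,y)=\delta^n(z)$. Define
$$\Phi(u,v)=\delta(v^{y^{-1}}u)=u^{-1}(v^{y^{-1}})^{-1}v\,u^y,\qquad M=\Phi\bigl(U(\mathcal O)\times U^-(\mathcal O)\bigr).$$
The morphism $T\times U\times U^-\to\mathbf G$ given by $(s,u,v)\mapsto s\Phi(u,v)$ reduces to the open immersion $(s,u,v)\mapsto su^{-1}v$. So by Hensel's lemma, every element of $\mathbf G(\mathcal O)$ whose reduction lies in $TUU^-$ has a unique expression $s\Phi(u,v)$ over $\mathcal O$.

Let $z=\Phi(u,v)\in M$. The element $v^{y^{-1}}u$ reduces into $U$, so it equals $sz'$ with $s\in T(\mathcal O)$ and $z'\in M$. Since $s$ commutes with $y$, we get $\delta(z')=\delta(sz')=z$. Thus $M\subseteq\delta(M)$, and hence $M\subseteq\delta^n(M)$.

Now let $g=u_0v_0\in U(k)U^-(k)$. By Hensel's lemma again, the equations
$$u^yu^{-1}=u_0,\qquad (v^{y^{-1}})^{-1}v=v_0$$
have unique solutions $u\in U(\mathcal O)$ and $v\in U^-(\mathcal O)$. Then $g^{u^y}=\Phi(u,v)\in M$. So $g$ is a value of $e_n$ over $\mathcal K$, and hence over $k$ by the Nullstellensatz. With (EG), this proves the first assertion.

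For the second, write $\sigma=\tau\theta$. Here $\theta$ is a power of Frobenius, and $\tau$ is either a graph automorphism (possibly trivial) or the special isogeny of a Suzuki or Ree type. Suppose there are infinitely many counterexamples. We may assume that $\tau$ is fixed. By (EG), we may assume that each counterexample has the form $u_0v_0$ with $u_0$ and $v_0$ fixed by $\sigma$. Pass to an ultraproduct $(k,\theta)$.

Extend $\theta$ to $\mathcal K$ by $t^r\mapsto t^r$, or by $t^r\mapsto t^{r/\sqrt p}$ in the Suzuki and Ree cases. Then $\sigma$ acts on the elements $\lambda(t)$ through a linear map of finite order that preserves our chamber. By averaging, we may choose $y$ fixed by $\sigma$.

The map $\sigma$ preserves $T(\mathcal O)$, $U(\mathcal O)$ and $U^-(\mathcal O)$. By the uniqueness statements above, every element in the construction is then fixed by $\sigma$. So $e_n(x,y)=u_0v_0$ has a $\sigma$-fixed solution over $\mathcal K$. By (H), it has one over $k$. This contradicts Łoś's theorem. ∎

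Proposition 6 proves Theorem C(2). It also proves Theorem C(1) for groups of Lie type of bounded rank.

## 7. Engel words in large rank

For sets, "scalar" will mean "identity". We use the following construction.

Let $W$ and $R$ be spaces. Suppose that elements $x_i^{(j)}\in I(W)$ satisfy
$$x^{(j)}_{i+1}=x^{(j)}_i\,x^{(j+1)}_i\qquad(0\le i<k,\ 0\le j<n),\tag{2}$$
$$x^{(j)}_0=x^{(j)}_k=1\qquad(0\le j\le n-2).\tag{3}$$
Write $z_i=x_i^{(n-1)}$ and $b_i=x_i^{(n)}$. On $W^{\perp k}\perp R$, put
$$x^{(j)}=x_0^{(j)}\perp\dots\perp x_{k-1}^{(j)}\perp1_R .$$
Let $s$ fix $R$ and move copy $i+1$ of $W$ to copy $i$, cyclically. Let $c\in\Omega(W\perp R)$ act on copy $0$ together with $R$.

For $j\le n-2$, the element $c$ commutes with $x^{(j)}$. So (2) and (3) give $[x^{(j)},cs]=x^{(j+1)}$. Taking one more commutator,
$$e_n(x^{(0)},cs)=b_0\perp\dots\perp b_{k-2}\perp\bigl((z_{k-1}\perp1_R)^{-1}(z_0\perp1_R)^c\bigr).\tag{4}$$

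**Lemma 7.** Let $h\in\Omega(R)$ be non-scalar, let $b$ be indecomposable, and let $N_0$ be a positive even integer. Then $h\perp b^{\perp N}$ is a value for some multiple $N$ of $N_0$.

*Proof.* We may add multiples of $N_0|A|$ copies of $b$ to $h$. So we may assume that $\dim R$ is large.

**Case 1: $b$ is not scalar.** Let $b'=b^{\perp N'}$ act on $W'$, where $N'$ is a multiple of $N_0|A|$ so large that $W'$ has a summand isomorphic to $R$. Put $W=W'\perp W'$ and $b''=b'\perp b'$. Then $b''$ is a non-central element of the quasisimple group $H=\Omega(W)$. Also $s\in\Omega$, since $|A|$ divides $N'$.

The element $1\perp b'\perp h$ is trivial on a summand isomorphic to $R$. So it equals $(z_0\perp1_R)^c$ for some $z_0\in H$ and $c\in I(W\perp R)$. After conjugating $z_0$ in $I(W)$, we may take $c\in\Omega(W\perp R)$. If $z_{k-1}=(b'\perp1)^{-1}$, the last block in (4) is $b''\perp h$. It therefore suffices to solve (2) and (3) in $H$, with these $z_0$ and $z_{k-1}$ and with every $b_i$ conjugate to $b''$.

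For $\gamma$ in the $H$-class of $b''$, the recursion (2) with $b_i=\gamma$ defines a permutation $T_\gamma$ of $H^n$. Let $S_i$ be the set of tuples reachable from $(1,\dots,1,z_0)$ in exactly $i$ such moves. The sizes $|S_i|$ are non-decreasing, so they are eventually constant. Thus, for large $i$, we have $S_{i+1}=S_iT_\gamma$ for every $\gamma$.

The permutation $T_\gamma^{-1}T_{\gamma'}$ multiplies the last coordinate by $\gamma^{-1}\gamma'$. These elements generate a non-central normal subgroup of $H$, hence all of $H$. So for large $i$, membership in $S_i$ does not depend on the last coordinate.

Suppose that, for large $i$, membership does not depend on the last $j<n$ coordinates. By (2), varying $x_i^{(n-j)}$ changes $x_{i+1}^{(n-j-1)}$ arbitrarily and leaves the earlier coordinates unchanged. So for large $i$, membership does not depend on the last $j+1$ coordinates.

By induction, $S_{k-1}=H^n$ for large $k$. In particular, we can reach $(1,\dots,1,z_{k-1}b'')T_{b''}^{-1}$ in $k-1$ moves. One further move $T_{b''}$ gives the required solution.

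**Case 2: $b$ is a scalar $\zeta$ on an atom.** We use (4) with no extra summand, taking $a,c\in\Omega(W)$ and
$$x_i^{(j)}=a^{\binom i{n-1-j}}\zeta^{\binom i{n-j}}.$$
These elements satisfy (2). They satisfy (3) provided that
$$a^{\binom kr}=\zeta^{\binom k{r+1}}=1\qquad(1\le r\le n).\tag{5}$$
Condition (5) also gives $\Theta(x^{(0)})=\Theta(\zeta1_W)^{\binom k{n+1}}=1$. The right side of (4) becomes
$$\zeta1_W\perp\dots\perp\zeta1_W\perp\zeta^{1-k}[a,c].\tag{6}$$

For sets, let $W$ be $R$ with a fixed point added if necessary, so that $|W|$ is even. Then $s$ is even. Write $h=[a,c]$ by (O), and let $k$ be a multiple of $n!$ times the order of $a$. Adding further fixed points to (6) finishes this case.

For the other spaces, let $M$ be a common multiple of $N_0$ and $(n+1)!\,(q^2-1)$.

*Claim.* There is a space $Z$, which is a sum of $M$ isomorphic spaces, such that $h\perp\zeta1_Z=[a,c]$ in $\Omega(R\perp Z)$ with the order of $a$ coprime to $M$.

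Assume the claim and put $W=R\perp Z$. Choose $k>1$ divisible by the order of $a$ with $k\equiv1\pmod M$. Then (5) holds, and $s\in\Omega$ because $k$ is odd. By (6), the sum of $h$ and the scalar $\zeta$ on $Z\perp W^{\perp(k-1)}$ is a value. This added space is a sum of $M$ isomorphic spaces, and $M$ is even. So it is a sum of copies of the atom of $b$, and the number of copies is a multiple of $M$. This proves the lemma, given the claim.

To prove the claim, use (EG) to write $h=uv$. Here $u$ and $v$ are upper and lower block unitriangular for a decomposition
$$R=\langle v_1\rangle\oplus\dots\oplus\langle v_r\rangle\oplus R_0\oplus\langle v_r'\rangle\oplus\dots\oplus\langle v_1'\rangle,$$
in which the $(v_i,v_i')$ are hyperbolic pairs and $R_0$ is anisotropic. In the linear case only the $\langle v_i\rangle$ occur.

Choose distinct integers $d_i>1$ with $d_i\equiv1\pmod M$. Let $Z$ be a sum of $\sum(d_i-1)$ hyperbolic planes, or lines in the linear case. Use $Z$ to enlarge the decomposition to
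$$W=R\perp Z=E_1\oplus\dots\oplus E_r\oplus R_0\oplus E_r'\oplus\dots\oplus E_1',\tag{7}$$
where $\dim E_i=d_i$, and $E_i$ and $E_i'$ are dual totally singular subspaces. Again, in the linear case only the $E_i$ occur.

Then $h\perp\zeta1_Z=u\ell v$, where $u$ and $v$ lie in the upper and lower block unitriangular subgroups $Q^+$ and $Q^-$ of $\Omega(W)$ for (7). The element $\ell=1_R\perp\zeta1_Z$ lies in $\Lambda=\prod\mathrm{SL}(E_i)\le\Omega(W)$. Its components are $\ell_i=\mathrm{diag}(1,\zeta,\dots,\zeta)$.

Let $\rho_i$ be a primitive prime divisor of $q^{d_i}-1$, so that $\rho_i>d_i>M$. Since $d_i$ is odd, there is an irreducible element $\alpha_i\in\mathrm{SL}(E_i)$ of order $\rho_i$.

The companion matrices of $\alpha_i$ and $\zeta\alpha_i$ differ in at most one row. So for some conjugate $\alpha_i'$ of $\alpha_i$, the matrix $(\zeta\alpha_i)^{-1}\alpha_i'$ fixes a hyperplane pointwise. Its determinant is $\zeta^{-1}$. If $\zeta\neq1$, it follows that $\alpha_i^{-1}\alpha_i'$ is conjugate to $\ell_i$. If $\zeta=1$, take $\alpha_i'=\alpha_i$.

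The centralizer of $\alpha_i$ in $\mathrm{GL}(E_i)$ contains elements of every determinant. After conjugating, we therefore have $\ell=\alpha^{-1}\alpha'$, where $\alpha$ and $\alpha'$ are conjugate in $\Lambda$ and have order $\prod\rho_i$.

The eigenvalues of $\alpha$ on different summands of (7) are disjoint. Indeed, the $\rho_i$ are distinct, and $-1$ is not a power of $q$ modulo $\rho_i$ because $d_i$ is odd. The same holds for $\alpha'$. So $\alpha$ and $\alpha'$ have trivial centralizers in $Q^\pm$.

By counting, $u\alpha^{-1}$ is $Q^+$-conjugate to $\alpha^{-1}$, and $\alpha'v$ is $Q^-$-conjugate to $\alpha'$. Therefore
$$u\ell v=(u\alpha^{-1})(\alpha'v)=[a,c],$$
with $a$ conjugate to $\alpha$ and $c\in\Omega(W)$. This proves the claim. ∎

*Proof of Theorem C(1).* By Proposition 6, two situations remain.

*Alternating groups, and classical groups over a fixed field.* Let $g\in\Omega(V)$ be non-scalar and not a value. By the proof of Theorem B, its indecomposable summands belong to a fixed finite list $b_1,\dots,b_r$. By Lemma 5, there is an even $N_0$ such that every $b_i^{\perp N_0}$ is a value. Write
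$$g=h\perp b_1^{\perp t_1N_0}\perp\dots\perp b_r^{\perp t_rN_0},$$
where $h$ contains between $1$ and $N_0$ copies of each $b_i$ that occurs in $g$.

Then $h$ is non-scalar, lies in $\Omega$, and has only finitely many possible isomorphism types. If some $t_i$ were large, Lemma 7 would show that $g$ is a value. So $\dim V$ is bounded.

*Symplectic and orthogonal groups over large fields.* Let $\dim V\ge8$ and let $g\in\Omega(V)$ be non-scalar. We show that $g$ is a value once $q$ is large in terms of $n$ alone. Here $A$ is an elementary abelian 2-group of order at most $4$, and the only scalars are $\pm1$. So Lemma 5 gives an $N_0$, independent of $q$, such that $b^{\perp N_0}$ is a value for every scalar $b$.

Set aside eight indecomposable summands on whose sum $g$ is non-scalar, or all summands if there are fewer than eight. From the other small summands, repeatedly discard collections of the following two kinds:

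- $N_0$ isomorphic scalar summands;
- eight non-scalar summands with the same image under $\Theta$.

A collection of the first kind is a value by the choice of $N_0$. One of the second kind lies in $\Omega$ and has dimension between $8$ and $32/\varepsilon$. It is therefore a value for large $q$, by Proposition 6.

The remaining small summands have total dimension at most some $C_1=C_1(n)$. If $\dim V_{\rm big}\ge2C_1/\varepsilon$, then $(\dagger)$ applies. Otherwise the undiscarded part of $g$ is a non-scalar element of $\Omega$, and its dimension is at least $8$ and bounded in terms of $n$. Proposition 6 applies to this part. In both cases $g$ is a value. ∎

## References

[BGG] T. Bandman, S. Garion, F. Grunewald, On the surjectivity of Engel words on PSL(2,q), *Groups Geom. Dyn.* 6 (2012), 409–439.

[CEG] V. Chernousov, E. Ellers, N. Gordeev, Gauss decomposition with prescribed semisimple part: short proof, *J. Algebra* 229 (2000).

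[DM] R. Dougherty, J. Mycielski, Representations of infinite permutations by words (II), *Proc. Amer. Math. Soc.* 127 (1999).

[EG] E. Ellers, N. Gordeev, On the conjectures of J. Thompson and O. Ore, *Trans. Amer. Math. Soc.* 350 (1998).

[Go] N. Gordeev, On Engel words on simple algebraic groups, *J. Algebra* 425 (2015).

[GKP] N. Gordeev, B. Kunyavskiĭ, E. Plotkin, Word maps on perfect algebraic groups, arXiv:1801.00381.

[Hr] E. Hrushovski, The elementary theory of the Frobenius automorphisms, arXiv:math/0406514. See also K. V. Shuddhodan, Y. Varshavsky, The Hrushovski–Lang–Weil estimates, *Algebr. Geom.* 9 (2022).

[JLO] S. Jambor, M. Liebeck, E. O'Brien, Some word maps that are non-surjective on infinitely many finite simple groups, arXiv:1205.1952.

[La] M. Larsen, Word maps have large image, *Israel J. Math.* 139 (2004).

[LS] M. Larsen, A. Shalev, Word maps and Waring type problems, *J. Amer. Math. Soc.* 22 (2009), 437–466.

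[LST] M. Larsen, A. Shalev, P. H. Tiep, The Waring problem for finite simple groups, *Ann. of Math.* 174 (2011), 1885–1950.

[LOST] M. Liebeck, E. O'Brien, A. Shalev, P. H. Tiep, The Ore conjecture, *J. Eur. Math. Soc.* 12 (2010); Commutators in finite quasisimple groups, *Bull. Lond. Math. Soc.* 43 (2011).

[LSp] A. Lucchini, P. Spiga, The Engel graph of almost simple groups, arXiv preprint, 2022.

[Sh] A. Shalev, Commutators, words, conjugacy classes and character methods, *Turkish J. Math.* 31 (2007), suppl., 131–148.

[ST] J. Schneider, A. Thom, Word images in symmetric and classical groups of Lie type are dense, arXiv:1802.09289.

[Wa] G. E. Wall, On the conjugacy classes in the unitary, symplectic and orthogonal groups, *J. Austral. Math. Soc.* 3 (1963).
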